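\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quests}[thm]{Questions}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\Wr}{\mathrm{W}}
\newcommand{\Nr}{\mathrm{N}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\oev}{\overline{\mathrm{ev}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Signatures of real hypersurfaces and sums of $2n$ squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

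\begin{abstract}
We compute the image of the signature on the unramified Witt group of a very general real hypersurface with bounded ovals, when its dimension $d\geq 4$ is a power of $2$. For a disconnected cubic, the cokernel is cyclic of order $4d$, and $\log_2d+2$ is the first degree in which unramified cohomology separates the components. In all other dimensions, we determine the image up to a factor $2$. The upper bounds rest on the fact that a positive polynomial on the $n$-sphere is a sum of $2n$ squares of rational functions. The lower bounds come from topological and Hodge-theoretic obstructions that apply in every degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective variety of dimension $d\geq1$ over $\R$, and let $S$ be the set of connected components of $X(\R)$. Set $G:=\mathrm{Gal}(\C/\R)$ and
$$\ell:=\lceil\log_2d\rceil.$$
We write $\Sigma_X\subset\Z^S$ for the image of the signature morphism on the unramified Witt group $\Wr_{\nr}(X)=\Hr^0(X,\mathbf{W})$, and $C_X:=\Z^S/\Sigma_X$ for its cokernel. We write $E^j_X\subset F^j_X\subset(\Z/2)^S$ for the images of $\Hr^j_G(X(\C),\Z/2)$ and of $\Hr^j_{\nr}(X,\Z/2)$ by evaluation at real points, which we denote by $\oev$. These images grow with $j$. The \emph{separation degree} $j(X)$ is the least $j$ such that $F_X^j=(\Z/2)^S$.

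The problem of describing $\Sigma_X$ goes back to Knebusch, who treated curves \cite{Kne}. Mah\'e \cite{Mah} showed that $C_X$ is a finite $2$-group, and Lerbet \cite{Ler} that it is killed by $2^d$. Colliot-Th\'el\`ene and Parimala \cite{CP} proved that $j(X)\leq d+1$, which Krasnov and van Hamel improved to $j(X)\leq d$ (see \cite[Theorem 1.1]{BL}).

Benoist and Lerbet \cite{BL} recently showed that very general disconnected cubic hypersurfaces attain both bounds for $d\leq4$, and that no cubic attains them for $d\geq 5$. They point out the lack of a usable obstruction for unramified classes of degree $\geq4$ \cite[Remark 3.10]{BL}. Here we find such obstructions, as well as constructions that match them.

\subsection{Hypersurfaces}

We call a connected component of the real locus of a hypersurface \emph{bounded} if some real hyperplane misses it.

\begin{thm}[Theorem \ref{thhyp}]
\label{main}
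Let $X\subset\Pb^{d+1}_\R$ be a smooth hypersurface. Assume that $X(\R)$ has $s\geq1$ connected components, at most one of which is unbounded.
\begin{enumerate}
\item One has $\Z+2^{\ell+2}\Z^S\subset\Sigma_X\subset\Z+2^{\ell+1}\Z^S$. If $s\geq2$, then $j(X)\in\{\ell+1,\ell+2\}$.
\item If $d\geq4$ is a power of $2$ and $X$ is very general, then
$$\Sigma_X=\Z+4d\,\Z^S\quad\text{and}\quad C_X\simeq(\Z/4d)^{s-1}.$$
If moreover $s\geq2$, then $j(X)=\log_2d+2$.
\end{enumerate}
\end{thm}

Very general means outside countably many proper Zariski-closed subsets of the parameter space. There is no condition on the degree. The hypothesis on the components holds for every disconnected cubic (Corollary \ref{corcubic}). Thus the value $16$ found in \cite{BL} for cubic fourfolds is the first case of the formula $4d$. Assertion (ii) fails for special hypersurfaces, so $C_X$ is not a deformation invariant in any of these dimensions (Proposition \ref{propspecial}).

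We also obtain exact values among intersections of two quadrics and abelian varieties.

\begin{thm}[Propositions \ref{propquadrics} and \ref{propell}]\,
\begin{enumerate}
\item Let $d\geq2$ and let $X\subset\Pb_\R^{d+2}$ be defined by $x_0^2=\sum_{i=1}^{d+1}x_i^2$ and $y^2=\sum_{i=1}^{d+1}a_ix_i^2$, where the $a_i>0$ are distinct. Then $C_X\simeq\Z/2^{\ell+1}$ and $j(X)=\ell+1$.
\item Let $d\geq 4$ be a power of $2$ and let $X$ be a very general product of $d$ real elliptic curves with disconnected real loci. Then $j(X)=\log_2d+2$.
\end{enumerate}
\end{thm}

\subsection{Sums of squares}

To construct unramified forms, one must write $-1$ as a sum of few squares along divisors. In $n$ variables, Pfister's theorem \cite{Pfi} expresses a nonnegative polynomial with $2^n$ squares. Benoist and Wittenberg lowered this to $2^{n-1}$ in low degree \cite{BW24}. Beraldo's proof of Lang's conjecture \cite{Ber} also yields exponential bounds. We need a linear bound, and its precise constant matters for Theorem \ref{main}\,(ii).

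\begin{thm}[Theorems \ref{thtorus} and \ref{thsphere}]
\label{squares}
Let $n\geq1$. A positive polynomial function on the sphere $\mathbb{S}^n$, or on the torus $(\mathbb{S}^1)^n$, is a sum of $2n$ squares of rational functions.
\end{thm}

We eliminate the variables one by one. A positive polynomial in one variable has a distinguished factor, whose roots lie in the upper half-plane, as in the Fej\'er--Riesz theorem. We single out this factor by the sign of a function on a finite cover of the parameter space, and descend by Scharlau's norm principle. Each step costs two squares. The use of sign conditions to isolate a real component, followed by multiplication by a Pfister form, is in the tradition of \cite{Mah}.

Theorem \ref{squares} also shows that the hypersurfaces of Theorem \ref{main} are close to extremal: for any $X$, the group $C_X$ is killed by $2^{\ell+3}<16d$ and $j(X)\leq\ell+3$ (Proposition \ref{propgeneral}). In particular, \cite[Questions 1.4 and 1.8]{BL} have negative answers for $d\geq7$.

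\subsection{Obstructions}

Our lower bounds compare unramified invariants of degree $j$ with equivariant cohomology in degree $2^{j-1}$.

\begin{thm}[Theorems \ref{thWitt} and \ref{thcoho}, Corollary \ref{corHodge}]
Fix $j\geq1$ and set $n:=2^{j-1}$.
\begin{enumerate}
\item One has $F_X^j\subset E_X^n$. If $\chi\in\Z^S$ and $2^j\chi\in\Sigma_X$, then $\chi\bmod 2$ lies in $E^n_X$.
\item Suppose that $j\geq3$ and that every Hodge class in $\Hr^n(X(\C),\Z)$ is the class of a cycle defined over $\R$. Then $F_X^j\subset E_X^{n-1}$.
\end{enumerate}
\end{thm}

The case $j=3$ of (ii) is contained in \cite[Corollary 3.9]{BL}. For larger $j$, we borrow from Voevodsky's proof of the Milnor conjecture \cite{VoeB} the idea of moving a class to a Chow group by motivic Steenrod operations. For quadratic forms, we use Wu classes of the equivariant bundles of Karoubi, Schlichting and Weibel \cite{KSW}.

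Our methods do not decide the following.

\begin{quests}
In Theorem \ref{main}, what is $\Sigma_X$ for very general $X$ when $d$ is not a power of $2$? Is the boundedness hypothesis needed in (ii)? Is the bound $2n$ of Theorem \ref{squares} optimal?
\end{quests}

\section{Sums of squares}

\subsection{Eliminating one variable}
\label{parelim}

\begin{lem}
\label{lemnorm}
Let $k$ be a formally real field and let $f\in k[t]$ be nonzero. Let $k'$ be a finite $k$-algebra such that $f$ is a sum of two squares in $k'[t]$. Let $u\in k'$ be such that $c:=-\Nr_{k'/k}(u)$ is a nonzero sum of $2n-2$ squares in $k$. Then $f$ is a sum of $2n$ squares in $k(t)$.
\end{lem}

\begin{proof}
The Pfister form $\varphi:=\langle1,1,-f,-f\rangle$ is hyperbolic over $L(t)$ for every residue field $L$ of $k'$. By Scharlau's norm principle \cite[VII, Theorem 4.3]{Lam}, norms of similarity factors are similarity factors, so every element of $\Nr_{L/k}(L^\times)$ is a similarity factor of $\varphi$ over $k(t)$. Now $-c$ is a product of such norms, and $\varphi$ represents $1$. Hence
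$$-c=z_1^2+z_2^2-f(w_1^2+w_2^2)$$
for some $z_i,w_i\in k(t)$. As $k(t)$ is formally real, $w_1^2+w_2^2\neq0$. So $f$ is the quotient of the sum of $2n$ squares $c+z_1^2+z_2^2$ by a sum of two squares. Apply the two-square identity to each of the $n$ pairs of squares.
\end{proof}

Let $k$ be a field containing $\R$ and let $f\in k[t]$ be monic of degree $2m\geq2$, with roots $\alpha_1,\dots,\alpha_{2m}$. For $I\subset\{1,\dots,2m\}$ of cardinality $m$, set
$$v_I:=\frac1{2i}\Big(\sum_{l\in I}\alpha_l-\sum_{l\notin I}\alpha_l\Big).$$
Let $p=t^m+\sum_{l=1}^mp_lt^{m-l}$ and $q=\sum_{l=1}^mq_lt^{m-l}$ have indeterminate coefficients. Let $k_f$ be the quotient of $k[p_1,\dots,p_m,q_1,\dots,q_m]$ by the coefficients of $p^2+q^2-f$, and set $v:=-q_1\in k_f$.

Over $k(i)$, the algebra $k_f$ classifies factorizations $f=(p+iq)(p-iq)$ into two monic factors of degree $m$. It is therefore a base change of the finite free extension of rings of invariants $\Z[T_1,\dots,T_{2m}]^{\mathfrak S_{2m}}\subset\Z[T_1,\dots,T_{2m}]^{\mathfrak S_m\times\mathfrak S_m}$. It follows that $k_f$ is finite over $k$ and that
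\begin{equation}
\label{normformula}
\Nr_{k_f/k}(P(v))=\prod_IP(v_I)\quad\text{for all }P\in k[T].
\end{equation}
This norm is a polynomial with rational coefficients in the coefficients of $f$ and $P$.

Suppose now that $f\in\R[t]$ has no real root. The multiset of the $v_I$ is stable under conjugation. Let $I_+$ and $I_-$ index the roots in the upper and lower half-planes, and define
$$\mu:=\sum_{l\in I_+}\im\alpha_l\quad\text{and}\quad\beta:=\min_l|\im\alpha_l|.$$
These positive numbers depend continuously on $f$, and $v_{I_\pm}=\pm\mu$. Since $\re v_I=\sum_{l\in I}\im\alpha_l$, we have
\begin{equation}
\label{gap}
\re v_I\leq\mu-2\beta\ \text{ if }I\neq I_+,\qquad \re v_I\geq-\mu+2\beta\ \text{ if }I\neq I_-.
\end{equation}

\subsection{Tori}

Let $A_n$ be the ring of rational functions on $(\Pb^1_\R)^n$ that are regular at all real points. Stereographic projection identifies polynomial functions on $(\mathbb S^1)^n$ with elements of $A_n$.

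\begin{thm}
\label{thtorus}
Let $n\geq1$. If $f\in A_n$ is positive on $\Pb^1(\R)^n$, then $f$ is a sum of $2n$ squares of rational functions.
\end{thm}

\begin{proof}
The case $n=1$ is classical, and we argue by induction. Let $k$ be the fraction field of $A_{n-1}$. Write $f$ as a quotient of two multihomogeneous forms without real zeros. After multiplying by a square, we may assume that $f=af_0$, where $a\in A_{n-1}$ is positive and $f_0\in A_{n-1}[t]$ is monic of degree $2m\geq2$, with no real root over any point of $\Pb^1(\R)^{n-1}$. Attach $\mu$, $\beta$ and the $v_I$ to the specializations of $f_0$ at these points. The Stone--Weierstrass theorem yields $\kappa\in A_{n-1}$ with
$$0<\mu+\sqrt a-\kappa<2\min(\beta,\sqrt a).$$
Set $k':=k_{f_0}[\lambda]/(\lambda^2-a)$ and $u:=\kappa-v-\lambda$. Then $f$ is a sum of two squares in $k'[t]$. By \eqref{normformula},
$$c:=-\Nr_{k'/k}(u)=-\prod_I(\kappa-v_I-\sqrt a)(\kappa-v_I+\sqrt a)$$
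lies in $A_{n-1}$. At a real point, the factor $\kappa-\mu-\sqrt a$ is negative. All others have positive real part by \eqref{gap}, and the nonreal ones come in conjugate pairs. So $c$ is positive. The induction hypothesis and Lemma \ref{lemnorm} conclude.
\end{proof}

\subsection{Spheres}

For $x\in\R^n$, set $r:=1+|x|^2$. Under stereographic projection, the ring of polynomial functions on $\mathbb S^n=\R^n\cup\{\infty\}$ is
$$B_n:=\R[1/r,x_1/r,\dots,x_n/r].$$
We call $f\in\R[x][1/r]$ \emph{round} if it is positive on $\R^n$ and if $f(x)\sim\gamma|x|^{2e}$ as $|x|\to\infty$, for some constants $\gamma>0$ and $e\in\Z$. Elements of $B_n$ that are positive on $\mathbb S^n$ are round. The leading form of a round polynomial is $\gamma|x|^{2e}$.

\begin{thm}
\label{thsphere}
A round function of $n\geq1$ variables is a sum of $2n$ squares of rational functions.
\end{thm}

\begin{proof}
We again use induction, starting from the classical case $n=1$. Write the variables as $(x,t)\in\R^{n-1}\times\R$, and set $r:=1+|x|^2$ and $k:=\R(x)$. Multiplying by a square, we may assume that our function $f$ is a polynomial with leading form $(|x|^2+t^2)^m$, where $m\geq1$. Attach $\mu$, $\beta$ and the $v_I$ to $f(x,\cdot)$.

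As $|x|\to\infty$, the coefficients of $|x|^{-2m}f(x,|x|T)$ differ from those of $(1+T^2)^m$ by $O(|x|^{-1})$. Near $(1+T^2)^m$, the sum of the roots close to $i$ is an analytic function of the coefficients, as it is given by a contour integral. Hence
\begin{equation}
\label{asymp}
\mu=m|x|+O(1),\qquad\beta\sim|x|,\qquad v_I=(e_I+o(1))|x|,
\end{equation}
where $e_I:=2\,\#(I\cap I_+)-m$. Note that $|e_I|<m$ for $I\neq I_\pm$. In particular, there are constants $\eta,C>0$ such that $\mu\geq\beta\geq\eta r^{1/2}$ and $|v_I|\leq Cr^{1/2}$ on $\R^{n-1}$. Choose $\delta,\varepsilon>0$ with $\delta C<\eta^4$, $\varepsilon<\eta^2$ and $\varepsilon^2<\delta\eta$.

By \eqref{asymp}, one has $\mu^2-m^2r=O(r^{1/2})$. This function therefore differs by at most $\frac\varepsilon2r^{3/4}$ from a continuous function with compact support. Approximate the latter within $\frac\varepsilon2$ by some $b\in B_{n-1}$, and set $\kappa:=m^2r+b$. Then
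\begin{equation}
\label{kappa}
|\mu^2-\kappa|\leq\varepsilon r^{3/4}\quad\text{and}\quad\mu^2-\kappa=O(r^{1/2}).
\end{equation}
Define
$$P(T):=(T^2-\kappa)^2-\delta rT\quad\text{and}\quad c:=-\Nr_{k_f/k}(P(v))=-\prod_IP(v_I)\in\R[x][1/r].$$
By Lemma \ref{lemnorm} and the induction hypothesis, it suffices to show that $c$ is round.

First, $(\mu^2-\kappa)^2\leq\varepsilon^2r^{3/2}<\delta r\mu$, so $P(\mu)<0<P(-\mu)$. For $I\neq I_\pm$, inequalities \eqref{gap} give $|v_I^2-\mu^2|\geq4\eta^2r$, whence
$$|v_I^2-\kappa|^2\geq9\eta^4r^2>|\delta rv_I|.$$
Thus $P(v_I)$ is nonzero, and it is positive if $v_I$ is real. As the nonreal $v_I$ come in conjugate pairs, $c$ is positive on $\R^{n-1}$.

Second, \eqref{asymp} and \eqref{kappa} show that $P(\pm\mu)\sim\mp\delta m|x|^3$, and that $P(v_I)\sim(e_I^2-m^2)^2|x|^4$ for $I\neq I_\pm$. So $c$ is equivalent to a positive constant times an even power of $|x|$.
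\end{proof}

\subsection{Varieties without real points}

Let $N\langle1\rangle$ denote the sum of $N$ squares, viewed as a quadratic form.

\begin{cor}
\label{cordiv}
Let $D$ be a prime divisor of $\A^n_\R$ on which a round polynomial vanishes, or a prime divisor of $(\Pb^1_\R)^n$ without real points. Then $2n\langle1\rangle$ is isotropic over $\R(D)$.
\end{cor}

\begin{proof}
Let $h\in\R[x_1,\dots,x_n]$ be an irreducible equation of $D$, with $h(0)>0$. In the first case, the leading form of $h$ has even degree and divides a power of $|x|^2$, which is irreducible if $n\geq2$. So $h$ is round. In the second case, $h$ is the product of a positive element of $A_n$ and of powers of the $1+x_i^2$. In both cases, $h$ is a sum of $2n$ squares. As $h$ has odd order along $D$, the terms of least order in this sum cancel, which gives an isotropic vector over $\R(D)$.
\end{proof}

\begin{cor}
\label{corlevel}
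Let $Y$ be an integral projective variety of dimension $e$ over $\R$ with $Y(\R)=\varnothing$. Then $(4e+2)\langle1\rangle$ is isotropic over $\R(Y)$.
\end{cor}

\begin{proof}
Embed $Y$ in a projective space and set $n:=2e+1$. As no $y\in Y(\C)$ is real, the pairs of real linear forms $(a,b)$ whose values at $y$ are $\R$-linearly dependent form a subset of codimension $1$. Since $n>\dim_\R Y(\C)$, we may choose $n$ general pairs $(a_i,b_i)$ such that, at every $y\in Y(\C)$, one of the $[a_i:b_i]$ is defined and nonreal. The closure $W$ of the image of the resulting rational map $Y\dashrightarrow(\Pb^1_\R)^n$ then has no real point.

Let $h_1,\dots,h_k$ be forms of one multidegree that generate the ideal sheaf of $W$, with $h_1$ vanishing to order $1$ along $W$. Let $h_0$ be a form of this multidegree not vanishing identically on $W$. For small $\varepsilon>0$, the hypersurface $\sum_{i\geq1}h_i^2+\varepsilon h_0h_1=0$ has no real point and is smooth at the generic point of $W$. Apply Corollary \ref{cordiv} to its component containing $W$. By the Lang--Nishimura lemma, $2n\langle1\rangle$ is isotropic over $\R(W)\subset\R(Y)$.
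\end{proof}

\section{Unramified forms with prescribed signatures}

If $V$ is a union of connected components of $X(\R)$, we write $1_V\in\Z^S$ for its characteristic function. We say that $V$ is \emph{detected in degree $j$} if $2^j1_V\in\Sigma_X$ and $1_V\bmod2$ lies in $F^j_X$. The next lemma is standard (compare \cite[Proof of Proposition 4.8]{BL}).

\begin{lem}
\label{lemdetect}
Let $g\in\R(X)^\times$ be negative on a dense open subset of $V$ and positive on a dense open subset of $X(\R)\setminus V$. Suppose that $N\langle1\rangle$ is isotropic over $\R(D)$ for every prime divisor $D\subset X$ along which $g$ has odd order. If $2^{j-1}\geq N$, then $V$ is detected in degree $j$.
\end{lem}

\begin{proof}
The Pfister form $2^{j-1}\langle1\rangle$ is hyperbolic over these fields $\R(D)$. Hence $2^{j-1}\langle1\rangle\otimes\langle1,-g\rangle$ has no residues, and it defines an element of $\Hr^0(X,\mathbf I^j)$ (see \cite[\S4.2.2]{BL}). Its signature is $2^j1_V$. Its image in $\Hr^j_{\nr}(X,\Z/2)$ evaluates to $1_V$ by \cite[(4.2)]{BL}.
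\end{proof}

\begin{prop}
\label{propgeneral}
The group $C_X$ is killed by $2^{\ell+3}$, and $j(X)\leq\ell+3$.
\end{prop}

\begin{proof}
Given $V$, the Stone--Weierstrass theorem provides a function $g$ with the signs required in Lemma \ref{lemdetect}, and without real zeros or poles. By Corollary \ref{corlevel}, the lemma applies with $N=4d-2\leq2^{\ell+2}$.
\end{proof}

On a hypersurface, a better choice of $g$ saves one degree.

\begin{thm}
\label{thoval}
Let $X\subset\Pb^{d+1}_\R$ be a smooth hypersurface. Every bounded component $V$ of $X(\R)$ is detected in degree $\ell+2$.
\end{thm}

\begin{proof}
Let $H$ be a real hyperplane missing $V$. Projection from a real point of $H\setminus X$ is a finite morphism $\pi:X\to\Pb^d_\R$. In adapted affine coordinates $(x,t)$ on the complement of $H$, one has $\pi(x,t)=x$, and $X$ has an equation $F(x,t)$ that is monic in $t$ of degree $\deg X$. Set $r:=1+|x|^2$ and
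$$Z:=\{(x,t)\in\R^d\times\C\mid F(x,t)=0\}.$$
On $Z$, one has $|t|=O(r^{1/2})$.

Choose a continuous function $\psi:\R^{d+1}\to\R$ with compact support, equal to $1$ on $V$ and to $0$ at the other real points of $X\setminus H$. Define $\varphi:Z\to\C$ by
$$\varphi(x,t):=\exp\big(\pm i\pi\psi(x,\re t)\big)\quad\text{if }\pm\im t\geq0.$$
The two formulas agree at the real points of $Z$. So $\varphi$ is continuous, has modulus $1$, commutes with conjugation, and equals $1$ outside a compact set.

On each fiber of $Z\to\R^d$, the function $\varphi-1$ is interpolated by a real polynomial in $t$. As $Z\to\R^d$ is proper, this polynomial approximates $\varphi-1$ within $\frac12$ on nearby fibers. A partition of unity gives finitely many $g_l\in\R[t]$ and continuous functions $\psi_l:\R^d\to\R$ with compact support such that $|\varphi-1-\sum_l\psi_lg_l|\leq\frac12$ on $Z$. Fix $M$ with $2M>\deg g_l$ for all $l$. Approximating $r^M\psi_l$ uniformly by $b_l\in B_d$, we obtain
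$$g:=1+r^{-M}\sum_lb_l(x)g_l(t)\quad\text{with }|g-\varphi|<1\text{ on }Z.$$
Thus $g$ is negative on $V$, positive at the other real points of $Z$, and nowhere zero on $Z$. Moreover, $g$ tends to $1$ at infinity on $Z$. Its norm $\Nr_\pi(g)\in\R[x][1/r]$ therefore has no real zero and tends to $1$ at infinity, so it is round.

Let $D\subset X$ be a prime divisor along which $g$ has nonzero order. If $D$ were contained in $H$, it would dominate the hyperplane at infinity of $\Pb_\R^d$. Then the $b_l$ would be regular along $D$ and the $r^{-M}g_l$ would vanish on it, so $g$ would be a unit along $D$. Hence $\pi(D)$ defines a prime divisor of $\A^d_\R$, on which $r$ or $\Nr_\pi(g)$ vanishes. By Corollary \ref{cordiv}, the form $2d\langle1\rangle$ is isotropic over $\R(\pi(D))\subset\R(D)$. Apply Lemma \ref{lemdetect} with $N=2d\leq2^{\ell+1}$.
\end{proof}

\section{Obstructions}

Let $\omega\in\Hr^1(G,\Z/2)$ be the generator. We refer to \cite[\S1]{BW20} for push-forwards and cycle classes in equivariant cohomology.

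\subsection{Unramified Witt groups}

\begin{lem}
\label{lemblowup}
Let $q\in\Wr_{\nr}(X)$. There is a composition $\pi:X'\to X$ of blowups with smooth centers such that the image of $q$ in $\Wr(\R(X))$ comes from $\Wr(X')$.
\end{lem}

\begin{proof}
The class $q$ is represented by nondegenerate forms on the members of a finite open cover of $X$. By induction, it suffices to glue two such forms $\mathscr E_1$ and $\mathscr E_2$, defined on open subsets $U_1$ and $U_2$, after blowing up $X$. The form $\mathscr E_1\perp-\mathscr E_2$ has a Lagrangian at the generic point. It defines a rational section of a Grassmann bundle over $U_1\cap U_2$. Extend this bundle to a projective $X$-scheme, and resolve the indeterminacy of the section by blowups with smooth centers. The Lagrangian then extends to a subbundle over the inverse image of $U_1\cap U_2$, so the two forms have the same Witt class there. The Mayer--Vietoris sequence for Witt groups of regular schemes \cite[Theorem 2.5]{Bal} glues their classes.
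\end{proof}

We will use the following condition.
\begin{equation}
\label{spin}
\Hr^1(X(\C),\Z/2)=0,\text{ and divisor classes span }\Hr^2(X(\C),\Z/2).
\end{equation}

\begin{thm}
\label{thWitt}
Let $j\geq1$ and $n:=2^{j-1}$. Let $\chi\in\Z^S$ be such that $2^j\chi\in\Sigma_X$. Then there is $\alpha\in\Hr^n_G(X(\C),\Z/2)$ with $\oev(\alpha)=\chi\bmod2$. If \eqref{spin} holds, one can arrange that the image of $\alpha$ in $\Hr^n(X(\C),\Z/2)$ is the reduction of an integral Hodge class.
\end{thm}

\begin{proof}
We may assume that $S\neq\varnothing$. By Lemma \ref{lemblowup}, there is a nondegenerate quadratic bundle $\mathscr E$ on some $X'$ whose signature is the pull-back of $2^j\chi$. Its rank is an even integer $2e$. By \cite[\S2]{KSW}, there is a $G$-equivariant real vector bundle $\mathscr E^+$ on $X'(\C)$, with complexification $\mathscr E(\C)$, whose fiber at a real point of signature $(a,b)$ contains the sign representation $\R(1)$ with multiplicity $b$. (It is a $G$-stable real form of $\mathscr E(\C)$ on which the quadratic form is positive definite.) Here $b=e-n\chi$.

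Let $\nu:=\Sq^{-1}(w)$ be the total Wu class, where $w$ is the total Stiefel--Whitney class. It is multiplicative. The equivariant class $\nu(\mathscr E^+-e\,\R(1))$ restricts at a real point to
$$(1+\omega+\omega^2+\omega^4+\cdots)^{-n\chi}=1+\chi\,\omega^n+\cdots,$$
because $n$ is a power of $2$. Set $\alpha:=\pi_*\nu_n(\mathscr E^+-e\,\R(1))$. Every component of $X(\R)$ meets the open subset over which $\pi$ is an isomorphism, so $\oev(\alpha)=\chi\bmod 2$.

If \eqref{spin} holds for $X$, it holds for $X'$. Then $w_1(\mathscr E^+)=0$ and $w_2(\mathscr E^+)=c_1(\mathscr L)\bmod2$ in ordinary cohomology, for some $\mathscr L\in\mathrm{Pic}(X'_\C)$. So $\mathscr E^+\oplus\mathscr L(\C)$ is a spin bundle. The universal Wu classes lift to $\Hr^*(B\mathrm{Spin},\Z)$ (see \cite[\S E.1]{HS}). Rationally, these lifts are polynomials in the Pontryagin classes, which for our bundle are, up to sign, Chern classes of $\mathscr E_\C\oplus\mathscr L\oplus\mathscr L^{-1}$. In addition, $\nu(\mathscr L(\C))$ is a polynomial in $c_1(\mathscr L)$. Hence all components of
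$$\nu(\mathscr E^+)=\nu(\mathscr E^+\oplus\mathscr L(\C))\,\nu(\mathscr L(\C))^{-1}$$
are reductions of integral Hodge classes. This property is preserved by $\pi_*$.
\end{proof}

\subsection{Unramified cohomology}

Let $\Hr^{p,q}$ denote motivic cohomology with $\Z/2$ coefficients. One has $\Hr^{*,*}(\R)=\Z/2[\rho,\tau]$ with $\rho\in\Hr^{1,1}$ and $\tau\in\Hr^{0,1}$. Realization in $G$-equivariant (equivalently, \'etale) cohomology sends $\rho$ to $\omega$ and $\tau$ to $1$.

The motivic operations $\Sq^i$ of \cite[\S9]{VoeA} have bidegree $(i,\lfloor i/2\rfloor)$. They act on cohomology with supports and commute with boundary maps. The operation $\Sq^1$ is a derivation, $\Sq^{2k+1}=\Sq^1\Sq^{2k}$, and
\begin{equation}
\label{Cartan}
\Sq^{2k}(xy)=\sum_{a+b=k}\Sq^{2a}x\,\Sq^{2b}y+\tau\sum_{a+b=k-1}\Sq^{2a+1}x\,\Sq^{2b+1}y.
\end{equation}
One has $\Sq^1\tau=\rho$, $\Sq^i\tau=0$ for $i\geq2$, and $\Sq^i\rho=0$ for $i\geq1$. In particular, the $\Sq^i$ are $\rho$-linear.

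For $j\geq3$, set $m:=2^{j-2}$ and
$$\theta:=(\Sq^{m-2}\Sq^1)\cdots(\Sq^{14}\Sq^1)(\Sq^6\Sq^1)(\Sq^2\Sq^1),$$
with one factor $\Sq^{2^{i+1}-2}\Sq^1$ for each $1\leq i\leq j-3$. This operation has bidegree $(2m-j-1,\,m-j+1)$.

\begin{lem}
\label{lemtheta}
Let $T>2^j$ be a power of $2$. Then $\theta$ commutes with multiplication by $\tau^T$, and $\theta(\tau^{T-1}\rho^j)=\tau^{T-m+1}\rho^{2m-1}$.
\end{lem}

\begin{proof}
We claim that $\Sq^{2k}\tau^a=\binom{a+k-1}{2k}\rho^{2k}\tau^{a-k}$ for $a\geq1$. This is clear if $a=1$ or $k=0$. By \eqref{Cartan}, $\Sq^{2k}\tau^{a+1}=\tau\Sq^{2k}\tau^a+\tau\rho\,\Sq^1\Sq^{2k-2}\tau^a$. The claim follows by induction on $a$, from Pascal's rule and the congruence
$$(a-k+1)\binom{a+k-2}{2k-2}\equiv\binom{a+k-1}{2k-1}\pmod 2.$$
By Lucas's theorem, $\Sq^i\tau^T=0$ for $0<i<T$, which gives the first assertion. Lucas's theorem also shows that $\binom{T-2}{2^{i+1}-2}$ is odd for $1\leq i\leq j-3$, so that
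$$\Sq^{2^{i+1}-2}\Sq^1(\tau^{T-2^i+1})=\rho^{2^{i+1}-1}\tau^{T-2^{i+1}+1}.$$
Composing these formulas gives the second assertion.
\end{proof}

\begin{thm}
\label{thcoho}
Let $j\geq1$ and $n:=2^{j-1}$. Then $F^j_X\subset E^n_X$. If $j\geq3$, every element of $F^j_X$ is the evaluation of the reduction of a class $\gamma\in\Hr^n_G(X(\C),\Z)$ such that $2\gamma$ is algebraic.
\end{thm}

\begin{proof}
For $j\leq2$, one has $n=j$ and $F_X^j=E_X^j$ (see \cite[Corollary 3.7]{BL}). Assume that $j\geq3$. Then $n=2m$ with $m$ even, so the $G$-module $\Z(m)$ is $\Z$.

Represent a given unramified class by $\sigma\in\Hr^j_G(U(\C),\Z/2)$, where $U\subset X$ is the complement of a closed subset $Z$ of codimension $\geq2$ (as in \cite[Proof of Theorem 3.8]{BL}). By \cite{VoeB}, the motivic complex $\Z/2(q)$ is the truncation in degrees $\leq q$ of the derived direct image of $\Z/2$ from the \'etale to the Zariski site. Hence $\sigma$ lifts to $\tilde\sigma\in\Hr^{j,j}(U)$. Moreover, the cone of the comparison map has cohomology sheaves $\mathscr H^a(\Z/2)$ for $a>q$, and their Gersten resolutions \cite{BO} show that $\Hr^i_Z(X,\mathscr H^a(\Z/2))=0$ for $i<2$. So the realization map
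$$\Hr^{p,q}_Z(X)\to\Hr^p_{G,Z(\C)}(X(\C),\Z/2)$$
is bijective for $p\leq q+2$. Taking $p=j+1$ and $q\in\{j-1,j\}$, we find $x\in\Hr_Z^{j+1,j-1}(X)$ with $\tau x=\partial\tilde\sigma$.

By Lemma \ref{lemtheta},
$$\tau^T\theta(x)=\partial\,\theta(\tau^{T-1}\tilde\sigma).$$
The class $\theta(x)$ lies in $\Hr_Z^{2m,m}(X)=\mathrm{CH}_{d-m}(Z)/2$. Lift it to a cycle $\xi$ of codimension $m$ in $X$, supported on $Z$. Let $\eta\in\Hr_G^{n-1}(U(\C),\Z/2)$ be the realization of $\theta(\tau^{T-1}\tilde\sigma)$. Then $\partial\eta$ is the class of $\xi$ modulo $2$, with supports in $Z$. Restricting to real points and using Lemma \ref{lemtheta} again, we see that $\oev(\eta)=\oev(\sigma)$ on $U(\R)$.

We now work with singular cochains on the Borel constructions. Let $z$ be an integral cocycle on $X$, vanishing on $U$, that represents the class of $\xi$ with supports. Since $\partial\eta$ is the reduction of this class, there is an integral cochain $y$ on $X$ with $dy\equiv z$ modulo $2$, whose reduction represents $\eta$ on $U$. Let $\gamma$ be the class of the cocycle $(dy-z)/2$. Then $2\gamma$ is the class of $-\xi$, and $\gamma|_U$ is the integral Bockstein of $\eta$. As $n$ is even, the Bockstein $\Hr^{n-1}(G,\Z/2)\to\Hr^n(G,\Z)$ and the reduction $\Hr^n(G,\Z)\to\Hr^n(G,\Z/2)$ are bijective. So $\gamma$ and $\sigma$ have the same evaluation on $U(\R)$, which is dense in $X(\R)$.
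\end{proof}

\subsection{The Hodge-theoretic obstruction}

\begin{cor}
\label{corHodge}
Let $j\geq3$ and $n:=2^{j-1}$. Suppose that every Hodge class in $\Hr^n(X(\C),\Z)$ is the class of a cycle defined over $\R$.
\begin{enumerate}
\item One has $F_X^j\subset E_X^{n-1}$.
\item If \eqref{spin} holds, and if $\chi\in\Z^S$ satisfies $2^j\chi\in\Sigma_X$, then $\chi\bmod2$ lies in $E_X^{n-1}$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorems \ref{thcoho} and \ref{thWitt}, the function under consideration is $\oev(\alpha)$ for some $\alpha\in\Hr^n_G(X(\C),\Z/2)$ whose image in $\Hr^n(X(\C),\Z/2)$ is the reduction of a Hodge class. Classes of real cycles of positive codimension vanish on a dense open subset, so they evaluate to zero. Subtracting such a class, we may assume that $\alpha$ vanishes in $\Hr^n(X(\C),\Z/2)$. The real-complex exact sequence \cite[\S2.1]{BL} gives $\alpha=\omega\smile\alpha'$, and then $\oev(\alpha)=\oev(\alpha')$.
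\end{proof}

\section{Examples}

\subsection{Hypersurfaces}

If $X$ is a smooth complete intersection, the weak Lefschetz theorem implies that $E_X^{d-1}$ consists of constant functions \cite[Proposition 2.4]{BL}.

\begin{prop}
\label{propci}
If $X$ is a smooth complete intersection, then $\Sigma_X\subset\Z+2^{\ell+1}\Z^S$, and $F_X^\ell$ consists of constant functions.
\end{prop}

\begin{proof}
Signatures have the parity of the rank, so $\Sigma_X\subset\Z+2\Z^S$. This settles the case $\ell=0$. For $1\leq j\leq\ell$, one has $2^{j-1}\leq d-1$. Theorem \ref{thcoho} gives the second assertion. As $\Sigma_X$ contains $\Z$, Theorem \ref{thWitt} shows that $\Sigma_X\subset\Z+2^j\Z^S$ implies $\Sigma_X\subset\Z+2^{j+1}\Z^S$, which gives the first.
\end{proof}

\begin{thm}
\label{thhyp}
Let $X\subset\Pb_\R^{d+1}$ be a smooth hypersurface such that $X(\R)$ has at most one unbounded component.
\begin{enumerate}
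\item One has $\Z+2^{\ell+2}\Z^S\subset\Sigma_X\subset\Z+2^{\ell+1}\Z^S$. Moreover, $F_X^\ell$ consists of constant functions and $F_X^{\ell+2}=(\Z/2)^S$.
\item If $d=2^\ell\geq4$ and $X$ is very general, then $\Sigma_X=\Z+4d\,\Z^S$, and $F_X^{\ell+1}$ consists of constant functions.
\end{enumerate}
\end{thm}

\begin{proof}
The constants and the characteristic functions of the bounded components generate $\Z^S$. So (i) follows from Theorem \ref{thoval} and Proposition \ref{propci}.

In (ii), we may assume that $X(\R)$ is disconnected, so that $\deg X\geq3$. By the Noether--Lefschetz theorem \cite{Del}, the rational Hodge classes of degree $d$ are the multiples of $h^{d/2}$, where $h$ is the hyperplane class. By the weak Lefschetz theorem, $h^{d/2}$ is indivisible in the torsion-free group $\Hr^d(X(\C),\Z)$, and \eqref{spin} holds. Corollary \ref{corHodge} therefore applies with $j=\ell+1$ and $n=d$. It shows that $F_X^{\ell+1}\subset E_X^{d-1}$ consists of constant functions. It also improves the inclusion $\Sigma_X\subset\Z+2^{\ell+1}\Z^S$ to $\Sigma_X\subset\Z+2^{\ell+2}\Z^S$, and (i) gives the reverse inclusion.
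\end{proof}

\begin{cor}
\label{corcubic}
Let $X$ be a smooth cubic hypersurface with $X(\R)$ disconnected. Then $C_X$ is cyclic of order $2^{\ell+1}$ or $2^{\ell+2}$. If $d=2^\ell\geq4$ and $X$ is very general, then $C_X\simeq\Z/4d$ and $j(X)=\ell+2$.
\end{cor}

\begin{proof}
We check that $X(\R)$ has two components, one of which is bounded. Some component $V'$ has nonzero class in $\Hr_d(\Pb^{d+1}(\R),\Z/2)$, and hence meets every real line. Let $V$ be another component. It is disjoint from $V'$, so its class is zero and it disconnects $\Pb^{d+1}(\R)$. Choose a real point $o\notin X$ that $V$ separates from $V'$. On a real line through $o$, both arcs from $o$ to a point of $V'$ meet $V$. This accounts for all three intersection points with $X$, so $X(\R)=V\sqcup V'$.

Choose coordinates with $o=[0:\dots:0:1]$ in which $X$ has equation $t^3+a(x)t+b(x)=0$. For real $x\neq0$, the three roots are real and distinct with sum zero, and $V$ corresponds to the two extreme roots. So $V$ misses the hyperplane $\{t=0\}$.
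\end{proof}

The smaller value allowed by Theorem \ref{thhyp}\,(i) occurs in every dimension $d\geq2$.

\begin{prop}
\label{propspecial}
For $d\geq2$, there is a smooth quartic hypersurface $X\subset\Pb_\R^{d+1}$ whose real locus consists of two bounded components, with $C_X\simeq\Z/2^{\ell+1}$ and $j(X)=\ell+1$.
\end{prop}

\begin{proof}
Let $q,q_0,\dots,q_d$ be general real quadratic forms in $x_0,\dots,x_{d+1}$, where $q$ has signature $(d+1,1)$, the form $q_0$ is small and positive definite, and $q_1,\dots,q_d$ are much smaller. They define a finite endomorphism of $\Pb_\R^{d+1}$. The quartic
$$X:=\{q^2=q_0^2+\dots+q_d^2\}$$
is smooth, by Kleiman's transversality theorem. Its real locus is a small perturbation of the two ellipsoids $\{q=\pm q_0\}$. The function $g:=(q-q_0)/x_0^2$ has opposite signs on the two components. If $g$ has odd order along $D$, then $q=q_0$ and $\sum_{i=1}^dq_i^2=0$ on $D$. The forms $q_1,\dots,q_d$ do not all vanish on $D$, since $\{q-q_0=q_1=\dots=q_d=0\}$ is finite. Apply Lemma \ref{lemdetect} with $N=d$, and Proposition \ref{propci}.
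\end{proof}

\subsection{Complete intersections of two quadrics}

\begin{prop}
\label{propquadrics}
Let $d\geq2$ and let $X\subset\Pb_\R^{d+2}$ be defined by $x_0^2=\sum_{i=1}^{d+1}x_i^2$ and $y^2=\sum_{i=1}^{d+1}a_ix_i^2$, where the $a_i>0$ are distinct. Then $C_X\simeq\Z/2^{\ell+1}$ and $j(X)=\ell+1$.
\end{prop}

\begin{proof}
The variety $X$ is smooth, and $X(\R)$ consists of two spheres, distinguished by the sign of $y/x_0$. Rescale $y$ so that $a_1=1$. The function $g:=(y+x_1)/(x_0+x_1)$ has the sign of $y/x_0$ wherever it is defined and nonzero. On a prime divisor $D$ in its zero or polar locus, one has $\sum_{i\geq2}a_ix_i^2=0$ or $\sum_{i\geq2}x_i^2=0$. The coordinates $x_2,\dots,x_{d+1}$ have only finitely many common zeros on $X$, so $d\langle1\rangle$ is isotropic over $\R(D)$. Apply Lemma \ref{lemdetect} with $N=d$, and Proposition \ref{propci}.
\end{proof}

\subsection{Products of elliptic curves}

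\begin{prop}
\label{propell}
Let $X$ be a product of $d$ real elliptic curves with disconnected real loci. Then $j(X)\in\{\ell+1,\ell+2\}$. If $d=2^\ell\geq4$ and $X$ is very general among such products, then $j(X)=\ell+2$.
\end{prop}

\begin{proof}
Each factor has a model $y^2=P(t)$, where $P$ is a positive quartic. The functions $t$ define a finite morphism $\pi:X\to(\Pb^1_\R)^d$ whose fibers over real points consist of real points. Let $g$ be a rational function with prescribed signs on $X(\R)$, without real zeros or poles. If $D$ is a component of its divisor, then $\pi(D)$ has no real point. By Corollary \ref{cordiv}, Lemma \ref{lemdetect} applies with $N=2d$, so $j(X)\leq\ell+2$.

By \cite[Proposition 2.11]{BL}, one has $E_X^{d-1}\neq(\Z/2)^S$. Theorem \ref{thcoho} then gives $j(X)\geq\ell+1$. If $X$ is very general, its Hodge classes are invariant under a finite index subgroup of the monodromy group $\mathrm{SL}_2(\Z)^d$. By the K\"unneth formula, they are integral combinations of products of the classes of the origins of the factors. These are classes of real cycles. When $d=2^\ell\geq4$, Corollary \ref{corHodge}\,(i) gives $F_X^{\ell+1}\subset E_X^{d-1}$, so $j(X)=\ell+2$.
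\end{proof}

\end{document}
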